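# Scattering for the defocusing NLS without repulsivity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Large-data scattering for the defocusing nonlinear Schrödinger equation with a potential has been known essentially only for potentials that are repulsive, or nearly so. We prove it for every nonnegative short-range potential on the line, and for every nonnegative radial short-range potential in higher dimensions. The data are arbitrary in $H^1$ and need not be radial. For $d\ge3$ the mass-critical and energy-critical powers are included. For radial wells in $\mathbb R^3$, scattering persists up to the coupling constant at which the first bound state appears. The main tool is an exact identity which turns a radial Morawetz multiplier for an operator $H_0$ into one for $H_0+U$, for any radial $U\ge0$.

## 1. Introduction

We study
$$i\partial_tu=Hu+F(u),\qquad F(u)=|u|^{p-1}u,\qquad H=-\nabla\cdot a\nabla+V, \tag{1.1}$$
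with data in $H^1(\mathbb R^d)$. The coefficients are real and bounded, and $a\equiv1$ unless $d=1$. Solutions are those given by the standard local theory [Caz]. They conserve mass and energy, so they are bounded in $H^1$.

### Previous results

For $H=-\Delta$, all solutions scatter when $p$ is mass-supercritical and energy-subcritical [GV, Na]. The same holds at the two critical powers [Do, CKSTT2, RV, Vi].

With a potential, the virial and Morawetz identities contain the term $-\int x\cdot\nabla V\,|u|^2$. The known theorems control it as follows.

* On the line, scattering holds for a repulsive delta potential [BV] and for $V\ge0$ with $xV'\le0$ [La1]. D'Ancona and Zanni [DZ] allow variable $a$, under the assumptions
$$a\ge a_0>0,\quad \lim_{|x|\to\infty}a=1,\quad V\ge0,\quad \langle x\rangle^2\big(V+a'^2+|a''|\big)\in L^1, \tag{1.2}$$
$$-(1-\delta)a\le xa'\le(\tfrac65-\delta)a,\qquad xV'\le0. \tag{1.3}$$
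* For $d\ge3$, Hong [Ho] and Carles [Car] allow $(x\cdot\nabla V)_+$ to be small.
* Lafontaine [La2] treats a sum of two repulsive potentials with convex level sets. There the trapping is unstable.

For general potentials, Tao [Ta] and Soffer–Stewart [SS] split solutions into a free wave and a (weakly) localized remainder, which is not shown to vanish. Under stable trapping by a metric, scattering has been proved after adding a damping term [LS1].

Hong [Ho, §1.3] asked whether repulsivity is necessary for large-data scattering. D'Ancona and Zanni expect that (1.2) alone should exclude compact solutions. In 2026 repulsivity is still described as the crucial assumption [LS2].

### New results

**Theorem A.** *Let $p>1+4/d$, and assume one of the following.*

1. *$d=1$, (1.2) holds, and $xa'(x)<2a(x)$ for all $x$.*
2. *$d=2$, $V$ is radial, and $0\le V\le C\langle x\rangle^{-\sigma}$ for some $\sigma>3$.*

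*Then for every $H^1$ solution of (1.1) there are $u_\pm\in H^1$ with $\|u(t)-e^{-itH}u_\pm\|_{H^1}\to0$ as $t\to\pm\infty$.*

On the line there is thus no condition on the size, shape, parity or derivative of $V\ge0$. The magnetic potential allowed in [DZ] is removed by a gauge transformation, so Theorem A contains their scattering theorem.

**Theorem B.** *Let $d\ge3$ and $1+\frac4d\le p\le1+\frac4{d-2}$. Let $V=V_1+V_2$, where $|V_j|+|\nabla V_j|\le C\langle x\rangle^{-\sigma}$ for some $\sigma>5/2$. Assume that $x\cdot\nabla V_2\le0$, that $V_1$ is radial, and that either*

1. *$V_1\ge0$, or*
2. *$d=3$ and $-\Delta\ge(1+\delta)(V_1)_-$ for some $\delta>0$, where $(V_1)_-=\max(-V_1,0)$.*

*Then every $H^1$ solution of (1.1) is global, and there are $u_\pm\in H^1$ with $\|u(t)-e^{it\Delta}u_\pm\|_{H^1}\to0$ as $t\to\pm\infty$.*

For example, $V$ may be an arbitrarily high barrier surrounding a ball. Such a barrier traps an open set of classical trajectories. To my knowledge, no large-data scattering theorem was known for such potentials in any dimension. For potentials of one sign in $\mathbb R^3$ we obtain the exact threshold.

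**Corollary C.** *Let $d=3$ and $7/3\le p\le5$. Let $V_0\ge0$ be radial and nonzero, with the decay in Theorem B. Put $\mu_*=\inf_f\int|\nabla f|^2/\int V_0|f|^2>0$, and let $V=\mu V_0$. If $\mu>-\mu_*$, all solutions scatter. If $\mu<-\mu_*$, some do not.*

The general nonradial potential for $d\ge2$, and coefficients with $xa'\ge2a$ somewhere, are not covered and remain open.

The new ingredient is Lemma 2.1. Morawetz weights adapted perturbatively to a small nonrepulsive part appear in [BRV, Car]. Our construction is exact and needs no smallness. The rest of the proof adapts known methods: stability theory, the interaction Morawetz identity [CKSTT1] in the form of [PV], and induction on energy in the style of Bourgain [Bo] and Nakanishi [Na].

Throughout, $r=|x|$, $\|\cdot\|_s$ is the $L^s(\mathbb R^d)$ norm, and $J=\operatorname{Im}(\bar u\nabla u)$. By time reversal it suffices to treat $t\to+\infty$.

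## 2. A comparison principle for Morawetz multipliers

For a real vector field $X\in W^{2,\infty}$, let $B_X=X\cdot\nabla+\frac12\operatorname{div}X$, and define
$$Q_X^H(f)=\int 2a\,\partial_jX_k\operatorname{Re}(\partial_jf\,\partial_k\bar f)-(X\cdot\nabla a)|\nabla f|^2+\frac a2\nabla\operatorname{div}X\cdot\nabla|f|^2+V\operatorname{div}(X|f|^2). \tag{2.1}$$
This form is continuous on $H^1$. Integration by parts gives
$$Q_X^H(f)=2\operatorname{Re}\langle Hf,B_Xf\rangle\qquad(f\in H^2).$$
Since $B_X$ is skew-symmetric, solutions of (1.1) satisfy the usual identity
$$\frac d{dt}\int X\cdot J=Q_X^H(u)+\frac{p-1}{p+1}\int\operatorname{div}X\,|u|^{p+1}. \tag{2.2}$$
To justify it for $H^1$ solutions, regularize by $(1+\epsilon H)^{-1}$ if $d=1$, and by convolution otherwise. The nonlinear term converges because $F(u)\in C_tL^2$ for $d\le2$. For $d\ge3$ it converges because $u$ and $\nabla u$ lie in all Strichartz spaces locally in time.

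Call $X_0=\gamma(r)\,x/r$ *admissible* if $X_0\in W^{2,\infty}$, $\gamma$ is nondecreasing, $\gamma(0)=0$ and $\gamma'(0)>0$. In particular $\operatorname{div}X_0\ge0$.

**Lemma 2.1.** *Let $a\ge a_0>0$ be Lipschitz, and let $H=H_0+U$, where $U\ge0$ is bounded and radial with $\int_0^\infty rU\,dr<\infty$. If $d=1$, neither $a$ nor $U$ need be even, and we require $xU\in L^1$. For every admissible $X_0$ there is $g\in C^1(\mathbb R^d)$ with*
$$C^{-1}\le g\le1,\qquad|\nabla g|\le C\langle x\rangle^{-1}, \tag{2.3}$$
*where $C$ depends only on $a_0$ and $U$, such that $X=g^{-2}X_0$ belongs to $W^{2,\infty}$ and satisfies*
$$\operatorname{div}X\ge\operatorname{div}X_0,\qquad Q_X^H(f)\ge Q_{X_0}^{H_0}(f/g)\quad\text{for all }f\in H^1. \tag{2.4}$$

*Proof.* If $d=1$, carry out the following construction on each half-line separately. Consider the Volterra equation
$$g(r)=1+\int_r^\infty\Gamma(r,s)U(s)g(s)\,ds,\qquad\Gamma(r,s)=\frac1{\gamma(s)}\int_r^s\frac\gamma a .$$
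Since $\gamma$ is nondecreasing, $0\le\Gamma\le s/a_0$. Iteration gives a nonincreasing solution with $1\le g\le\exp\big(a_0^{-1}\int_0^\infty sU\,ds\big)$. Divide it by $g(0)$, so that $g(0)=1$, and put
$$\kappa(r)=\int_r^\infty\frac{Ug}{\gamma}\,ds\ge0 .$$
Then
$$a\nabla g=-\kappa X_0,\qquad X_0\cdot\nabla\kappa=-Ug. \tag{2.5}$$
We have $\gamma\kappa\le\int_r^\infty U\le C\langle r\rangle^{-1}$, which gives (2.3).

Near the origin $\kappa=O(|\log r|)$, so $\nabla g$ is continuous and vanishes at $0$. By (2.5), $|D^2g|\lesssim1+\kappa$. Hence $g\in H^2_{loc}$ and $|X_0||D^2g|$ is bounded, so $X\in W^{2,\infty}$. Also
$$\operatorname{div}X=g^{-2}\operatorname{div}X_0+2a^{-1}g^{-3}\kappa|X_0|^2\ge\operatorname{div}X_0 .$$

By (2.5), $\nabla\cdot(a\nabla g)=Ug-\kappa\operatorname{div}X_0$. For $w\in C_c^\infty$ we therefore have
$$H(gw)=gH_0w+2\kappa B_{X_0}w,\qquad B_X(gw)=g^{-1}B_{X_0}w .$$
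Pairing these two identities gives
$$\boxed{\;Q_X^H(gw)=Q_{X_0}^{H_0}(w)+4\int\frac\kappa g\,|B_{X_0}w|^2.\;}$$
Drop the last term. By (2.3), multiplication by $g$ is an isomorphism of $H^1$, so (2.4) follows by density. ∎

## 3. The Morawetz estimate for $d\ge3$

Assume the hypotheses of Theorem B. Fix $0<\varepsilon<\min(1,2\sigma-5)$ and set
$$\|f\|_{LE}^2=\int\langle x\rangle^{-1-\varepsilon}|\nabla f|^2+\langle x\rangle^{-3-\varepsilon}|f|^2 .$$

**Lemma 3.1.** *Let $W=(V_1)_-$. There is an admissible $X_0$ with $Q_{X_0}^{-\Delta-W}(f)\gtrsim\|f\|_{LE}^2$.*

*Proof.* **Case 1: $W=0$.** Let $\phi_s=(s^2+r^2)^{1/2}$ and $X_0=\int_1^\infty\nabla\phi_s\,s^{-1-\varepsilon}ds$. This field is admissible. By (2.1),
$$Q_{\nabla\phi_s}^{-\Delta}(f)=\int2D^2\phi_s(\nabla f,\nabla\bar f)-\tfrac12\Delta^2\phi_s\,|f|^2 .$$
Here $D^2\phi_s\ge s^2\phi_s^{-3}$ and
$$-\Delta^2\phi_s=(d-1)(d-3)\phi_s^{-3}+6(d-3)s^2\phi_s^{-5}+15s^4\phi_s^{-7}.$$
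All terms are nonnegative. The range $\langle x\rangle\le s\le2\langle x\rangle$ gives the claim.

**Case 2: $d=3$ and $-\Delta\ge(1+\delta)W$.** Let $\psi''=-W\psi$ with $\psi(0)=0$ and $\psi'(0)=1$. Test the hypothesis on $\psi(\min(r,R))/r\in\dot H^1(\mathbb R^3)$. With $b=\delta/(1+\delta)$ this gives
$$\psi(R)\psi'(R)=\int_0^R(\psi'^2-W\psi^2)\ge b\int_0^R\psi'^2>0 .$$
So $\psi$ is positive, increasing and concave. By Cauchy–Schwarz the same inequality gives $\psi\le r\psi'/b$. Hence $\psi''\ge-b^{-1}rW\psi'$, and
$$\exp\Big(-b^{-1}\int_0^\infty rW\,dr\Big)\le\psi'\le1 .$$
Thus $\varphi=\psi/r$ satisfies $\varphi\simeq1$, $|\nabla\varphi|\lesssim\langle r\rangle^{-1}$ and $-\Delta\varphi=W\varphi$. Define
$$\theta(r)=\int_r^\infty\psi(s)^{-2}\int_0^s\psi(\tau)^2\langle\tau\rangle^{-3-\varepsilon}d\tau\,ds,\qquad\gamma=\psi^{-2}\int_0^r\psi^2\theta,\qquad X_0=\gamma\frac xr .$$

We have $0<\theta\lesssim\langle r\rangle^{-1}$, so $\gamma$ is bounded. The functions $\varphi$ and $\theta$ are $C^2$ on $\mathbb R^3$, and so is
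$$X_0(x)=x\,\varphi(x)^{-2}\int_0^1t^2(\varphi^2\theta)(tx)\,dt .$$
For $r\ge1$, the identity $\gamma'=\theta-2\gamma\psi'/\psi$ shows that $\gamma'$ and $\gamma''$ are bounded. Hence $X_0\in W^{2,\infty}$.

Next we bound $\gamma'$ from below. The function $h=\psi\theta>0$ satisfies $h''=-Wh-\psi\langle r\rangle^{-3-\varepsilon}$. A positive concave function on a half-line is nondecreasing, so
$$h'(r)\ge\int_r^\infty\psi\langle s\rangle^{-3-\varepsilon}ds\gtrsim\langle r\rangle^{-1-\varepsilon}.$$
Since $\psi'$ and $h'$ are nonincreasing,
$$\psi^3\gamma'=\psi^2h-2\psi'\int_0^r\psi h\ \ge\ \psi^2h-\int_0^r(\psi^2)'h=\int_0^r\psi^2h'\ \ge\ h'(r)\int_0^r\psi^2 .$$
Hence $\gamma'\gtrsim\langle r\rangle^{-1-\varepsilon}$, and $X_0$ is admissible. The symmetric matrix $DX_0$ has eigenvalues $\gamma'$ and $\gamma/r$, so $DX_0\gtrsim\langle r\rangle^{-1-\varepsilon}$.

Finally, write $f=\varphi v$. Since $\operatorname{div}(\varphi^2X_0)=\varphi^2\theta$,
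$$(-\Delta-W)f=-\varphi^{-1}\nabla\cdot(\varphi^2\nabla v),\qquad B_{X_0}f=\varphi\,(X_0\cdot\nabla v+\tfrac12\theta v).$$
Integrate by parts and use $-\nabla\cdot(\varphi^2\nabla\theta)=\varphi^2\langle x\rangle^{-3-\varepsilon}$. This gives
$$Q_{X_0}^{-\Delta-W}(f)=\int2\varphi^2DX_0(\nabla v,\nabla\bar v)+\tfrac12\langle x\rangle^{-3-\varepsilon}|f|^2\gtrsim\|f\|_{LE}^2.\qquad∎$$

**Proposition 3.2.** *On its interval of existence $I$, every $H^1$ solution satisfies*
$$\int_I\Big(\|u\|_{LE}^2+\int\frac{|u|^{p+1}}{\langle x\rangle}dx\Big)dt\le C\sup_I\|u\|_2\|\nabla u\|_2 .$$
*In particular,*
$$Vu\in L^2\big(I;W^{1,\frac{2d}{d+2}}\big). \tag{3.1}$$

*Proof.* Take $X_0$ from Lemma 3.1, and put $H_0=-\Delta-W+V_2$ and $U=(V_1)_+$. The term $V_2$ adds $-\int X_0\cdot\nabla V_2\,|f|^2\ge0$ to the form. Lemma 2.1 then gives a bounded field $X$ with
$$Q_X^H(f)\gtrsim\|f/g\|_{LE}^2\gtrsim\|f\|_{LE}^2,\qquad\operatorname{div}X\ge(d-1)\gamma/r\gtrsim\langle x\rangle^{-1}.$$
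Integrating (2.2) proves the estimate. Since $\langle x\rangle^{(3+\varepsilon)/2-\sigma}\in L^d$, Hölder's inequality gives (3.1). ∎

## 4. Strichartz estimates and stability

In this section $p\ge1+4/d$, and $p<1+\frac4{d-2}$ if $d\ge3$. Define
$$m=p+1,\qquad\frac2q=d\Big(\frac12-\frac1m\Big),\qquad\frac{p-1}\alpha=1-\frac2q,\qquad S(I)=L^\alpha(I;L^m).$$
Then $2<q\le m$ and $q\le\alpha<\infty$. If $p>1+4/d$, then $q<m$ and $q<\alpha$.

Let $A$ be $-\Delta$ or $H$, and suppose that
$$\|e^{-itA}f\|_m\le C|t|^{-2/q}\|f\|_{m'}. \tag{4.1}$$
Write $\mathcal DG=\int_{t_0}^te^{-i(t-s)A}G(s)\,ds$. The Hardy–Littlewood–Sobolev inequality and the $TT^*$ argument give
$$\|e^{-itA}f\|_{L^qL^m}\lesssim\|f\|_2,\qquad\|\mathcal DG\|_{L^qL^m\cap L^\infty L^2}\le C_S\|G\|_{L^{q'}L^{m'}},\qquad\|\mathcal DG\|_S\lesssim\|G\|_{L^{\alpha/p}L^{m'}}. \tag{4.2}$$
The last bound uses $1+1/\alpha=2/q+p/\alpha$. By Hölder's inequality,
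$$\begin{aligned}\|F(u)-F(v)\|_{L^{q'}L^{m'}}&\lesssim(\|u\|_S+\|v\|_S)^{p-1}\|u-v\|_{L^qL^m},\\ \|F(u)-F(v)\|_{L^{\alpha/p}L^{m'}}&\lesssim(\|u\|_S+\|v\|_S)^{p-1}\|u-v\|_S.\end{aligned} \tag{4.3}$$

**Lemma 4.1.** *For each $K$ there is $\eta(K)>0$ with the following property. Suppose $u,v\in C([t_0,\infty);H^1)$ satisfy*
$$u-v=\mathcal R-i\mathcal D\big(F(u)-F(v)\big),\qquad\|v\|_S\le K,\qquad\|\mathcal R\|_S\le\eta(K).$$
*Then $\|u\|_{S([t_0,\infty))}\le K+1$.*

*Proof.* Let $0<\lambda\le1$. Split $[t_0,\infty)$ into at most $1+(K/\lambda)^\alpha$ intervals $[t_j,t_{j+1})$ on each of which $\|v\|_S\le\lambda$. Put $y(t)=\|u-v\|_{S([t_0,t])}$. As long as $y(t)\le\lambda$, (4.2) and (4.3) give, for $t\in[t_j,t_{j+1})$,
$$y(t)\le\eta+C(2K+1)^{p-1}y(t_j)+C(3\lambda)^{p-1}y(t).$$
Fix $\lambda$ so that $C(3\lambda)^{p-1}\le\frac12$. Induction on $j$ gives $y\le C(K)\eta$. This is less than $\lambda$ for small $\eta$, and continuity concludes the proof. ∎

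## 5. Proofs of Theorem B and Corollary C

By (3.1), the potential is a small forcing term at late times. We compare $u$ with a solution of the free equation $i\partial_tv+\Delta v=F(v)$.

**The case $p<1+\frac4{d-2}$.** Here $u$ is global. Solutions of the free equation satisfy $\|v\|_{S(\mathbb R)}\le K$, where $K$ depends only on a bound for $\|v(0)\|_{H^1}$. This is Dodson's theorem [Do] for $p=1+4/d$, and is classical for larger $p$ (see [GV, TVZ]).

Take $v(T)=u(T)$. The identity in Lemma 4.1 then holds with $A=-\Delta$, $t_0=T$ and
$$\mathcal R=-i\int_T^te^{i(t-s)\Delta}Vu\,ds .$$
By (3.1) and the endpoint Strichartz estimate [KT], $\mathcal R$ tends to $0$ in $L^qL^m\cap L^\infty H^1\subset S$ as $T\to\infty$. Lemma 4.1 gives $u\in S([0,\infty))$.

We also have $\|F(u)\|_{L^{q'}W^{1,m'}}\lesssim\|u\|_S^{p-1}\|u\|_{L^qW^{1,m}}$. Split $[0,\infty)$ into finitely many intervals on which $\|u\|_S$ is small. The Strichartz estimates and (3.1) then give $u\in L^qW^{1,m}$, and so $F(u)\in L^{q'}W^{1,m'}$. Hence $\int_0^\infty e^{-is\Delta}(Vu+F(u))\,ds$ converges in $H^1$, and $u$ scatters.

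**The case $p=1+\frac4{d-2}$.** Let $Z(I)=L^{2(d+2)/(d-2)}(I\times\mathbb R^d)$. We use two known theorems.

* Free solutions with $\|\nabla v(t_0)\|_2\le E$ are global, and $\|v\|_{Z(\mathbb R)}\le K=K(E)$ [CKSTT2, RV, Vi].
* Given $E$ and $L$, there is $\eta(E,L)>0$ such that the following holds [TV; KV, Theorem 3.8]. Let $i\partial_tu+\Delta u=F(u)+e$ on a compact interval $I\ni t_0$, with
$$\|\nabla u\|_{L^\infty L^2}\le E,\qquad\|u\|_{Z(I)}\le L,\qquad\|\nabla e\|_{L^2L^{2d/(d+2)}}\le\eta .$$
Then the free solution with $v(t_0)=u(t_0)$ satisfies $\|u-v\|_{Z(I)}\le1$.

Let $[0,T_*)$ be the maximal forward interval of $u$, and let $E=\sup\|\nabla u\|_2<\infty$. By (3.1) there is $T<T_*$ such that $e=Vu$ satisfies the last bound on $[T,T_*)$, with $\eta=\eta(E,K+2)$. If $\|u\|_{Z([T,T'])}=K+2$ for some $T'<T_*$, the two theorems give $\|u\|_{Z([T,T'])}\le K+1$, a contradiction. So $u\in Z([0,T_*))$.

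With $\rho=2+4/d$ we have $\|F(u)\|_{L^{\rho'}W^{1,\rho'}}\lesssim\|u\|_Z^{p-1}\|u\|_{L^\rho W^{1,\rho}}$. As in the previous case, $e^{-it\Delta}u(t)$ converges in $H^1$ as $t\uparrow T_*$. Hence $T_*=\infty$ and $u$ scatters. This proves Theorem B. ∎

**Proof of Corollary C.** For $\mu>-\mu_*$, apply Theorem B.

For $\mu<-\mu_*$, choose $\omega>0$ so that the form of $H+\omega$ takes a negative value. The functional
$$\langle(H+\omega)f,f\rangle+\tfrac2{p+1}\|f\|_{p+1}^{p+1}$$
then takes negative values too. It is coercive and weakly lower semicontinuous on $H^1$, because $V$ is bounded and tends to $0$. A minimizer $f$ is therefore nonzero, and $e^{i\omega t}f$ is a solution that does not scatter. ∎

## 6. Proof of Theorem A

### 6.1. The dispersive estimate

Under our hypotheses $H\ge0$ has purely absolutely continuous spectrum. We claim that $\|e^{-itH}\|_{L^1\to L^\infty}\le C|t|^{-d/2}$, so that (4.1) holds with $A=H$.

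For $d=1$, substitute $y=\int_0^xa^{-1/2}$ and $f(x)=a^{-1/4}\tilde f(y)$. This turns $H$ into $-\partial_y^2+\widetilde V$, where
$$\widetilde V=V+\frac{a''}4-\frac{a'^2}{16a},\qquad\langle y\rangle^2\widetilde V\in L^1 .$$
For such potentials the estimate holds whether or not zero is a resonance [GS, Theorem 1].

For $d=2$ and $V\not\equiv0$, Schlag [Sc] proves the estimate when $|V|\lesssim\langle x\rangle^{-\sigma}$ with $\sigma>3$ and zero is a regular point. The latter means that $H\psi=0$ has no nonzero bounded solution. A bounded real solution satisfies $\Delta\psi^2=2|\nabla\psi|^2+2V\psi^2\ge0$. Bounded subharmonic functions on $\mathbb R^2$ are constant, so $\psi=0$.

Put
$$\|f\|_*^2=\langle(H+1)f,f\rangle\simeq\|f\|_{H^1}^2,\qquad\mathcal E(f)=\|f\|_*^2+\tfrac2m\|f\|_m^m .$$
The quantity $\mathcal E$ is conserved. We say that a nonnegative quantity *vanishes in mean* if its average over a time interval of length $T$ tends to $0$ as $T\to\infty$. The convergence is required to be uniform over all such intervals and all solutions with $\mathcal E\le E$, for each $E$.

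### 6.2. Decay in mean

**Lemma 6.1.** *For each $\varrho>0$, $\int_{|x|\le\varrho}(|\nabla u|^2+|u|^2)$ vanishes in mean.*

*Proof.* If $d=1$, (1.2) implies that $a'$ is continuous and $|a'|\le C\langle x\rangle^{-2}$. So in both dimensions $2a-x\cdot\nabla a\ge\delta_0$ for some $\delta_0>0$.

Let $\gamma_1$ be smooth and nondecreasing, equal to $r$ on $[0,1]$ and constant on $[2,\infty)$. For $R\ge1$ let $X_0=R\gamma_1(r/R)\,x/r$. Then $|X_0|\le CR$, $DX_0\ge0$ and $|\nabla\operatorname{div}X_0|\le C/R$. With $H_0=-\nabla\cdot a\nabla$, formula (2.1) gives
$$Q_{X_0}^{H_0}(w)\ge\delta_0\int_{|x|\le R}|\nabla w|^2-\frac CR\|w\|_{H^1}^2 .$$
Apply Lemma 2.1 with $U=V$. The constants in (2.3) do not depend on $R$. Integrating (2.2) over an interval $I$ of length $T$ yields
$$\frac1T\int_I\int_{|x|\le R}\big(|\nabla(u/g)|^2+|u|^{p+1}\big)\le C_E\Big(\frac RT+\frac1R\Big).$$
Take $R=\sqrt T$. The lemma follows from $|\nabla u|^2\le2|\nabla(u/g)|^2+C|u|^2$ and Hölder's inequality on $\{|x|\le\varrho\}$. ∎

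This proof works for every $p>1$. For instance, it excludes nonzero solutions with precompact orbit for the cubic equation on the line.

Let $\nu(f)=\sup_Q\|f\|_{L^2(Q)}$, where $Q$ ranges over unit cubes. Summing the Gagliardo–Nirenberg inequality over a tiling gives $\|f\|_{2+4/d}^{2+4/d}\lesssim\nu(f)^{4/d}\|f\|_{H^1}^2$. Interpolating with $H^1\subset L^{2m}$, we get, for some $\vartheta>0$,
$$\|f\|_m\le C_E\,\nu(f)^\vartheta\qquad\text{whenever }\mathcal E(f)\le E. \tag{6.1}$$

**Lemma 6.2.** *Given $E,\epsilon,L>0$, there is $T$ with the following property. If $\mathcal E(u)\le E$, every time interval of length $T$ contains a subinterval of length $L$ on which $\|u(t)\|_m<\epsilon$.*

*Proof.* Let $\phi=\langle x\rangle$ and $Y(t)=\nabla\phi*|u(t)|^2$. This field is bounded in $W^{2,\infty}$. Since $\partial_t|u|^2=-2\operatorname{div}(aJ)$, we have $\partial_tY=-2D^2\phi*(aJ)$. By (2.1) and (2.2),
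$$\frac d{dt}\int Y\cdot J=P+\frac{p-1}{p+1}\iint\Delta\phi(x-y)\,|u(x)|^{p+1}|u(y)|^2+\mathrm{Err},$$
where
$$P=\iint\partial_j\partial_k\phi(x-y)\Big[2|u(y)|^2\operatorname{Re}(\partial_ju\,\partial_k\bar u)(x)+\tfrac12\partial_j|u|^2(x)\,\partial_k|u|^2(y)-2J_j(x)J_k(y)\Big],$$
$$|\mathrm{Err}|\le C_E\int(|a-1|+|\nabla a|)(|u|^2+|\nabla u|^2)+V|u|(|u|+|\nabla u|).$$

With $G=\bar u(y)\nabla u(x)+u(x)\nabla\bar u(y)$, expanding the square shows that
$$P=\iint D^2\phi(x-y)(G,\bar G)\ge0 .$$
The region $|x|>\varrho$ contributes to the bound for $|\mathrm{Err}|$ at most
$$C_E\Big(\sup_{|x|>\varrho}(|a-1|+|\nabla a|)+\|V\|_{L^4(|x|>\varrho)}\Big),$$
which tends to $0$ as $\varrho\to\infty$. By Lemma 6.1, $|\mathrm{Err}|$ therefore vanishes in mean.

Since $\Delta\phi$ is continuous and positive, the remaining double integral is at least $c\,\nu(u)^{p+3}$. The quantity $\int Y\cdot J$ is bounded. Hence $\nu(u)^{p+3}$ vanishes in mean, and by (6.1) so does $\|u\|_m$.

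Finally, $u$ is bounded in $H^1$ and $\partial_tu$ is bounded in $H^{-1}$. So $\|u(t)\|_m$ is uniformly continuous, with a modulus depending only on $E$. If it reached $\epsilon$ in every subinterval of length $L$, its average would be at least $c(E,\epsilon,L)>0$. This is impossible for large $T$. ∎

### 6.3. Induction on energy

Let $K(E)=\sup\{\|u\|_{S([0,\infty))}:\mathcal E(u)\le E\}$, with $K(E)=0$ for $E\le0$.

**Proposition 6.3.** *$K(E)<\infty$ for every $E$.*

*Proof.* Fix $E_0$. It suffices to find $\delta=\delta(E_0)>0$ such that, for $E\le E_0$, $K(E-\delta)<\infty$ implies $K(E)<\infty$.

**Step 1: constants depending only on $E_0$.** On an interval $I$ where $\|u(t)\|_m\le\epsilon$, we have
$$\|F(u)\|_{L^{q'}L^{m'}}\le\epsilon^{m-q}\|u\|_{L^qL^m}^{q-1},\qquad\|u\|_S\le\epsilon^{1-q/\alpha}\|u\|_{L^qL^m}^{q/\alpha}.$$
By (4.2) and a continuity argument, we can fix $\epsilon>0$ so that on every such interval
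$$\|u\|_{S(I)}\le1,\qquad\|F(u)\|_{L^{q'}(I;L^{m'})}\le1. \tag{6.2}$$

By (6.1) there is $c_0>0$ such that $\|u(t_*)\|_m\ge\epsilon$ implies $\|u(t_*)\|_{L^2(Q)}\ge c_0$ for some unit cube $Q$. Let $z$ be its centre. For a Lipschitz cutoff $\chi$ we have $|\frac d{dt}\int\chi|u|^2|\le C\|\nabla\chi\|_\infty$. Hence, for a large constant $C_1$,
$$\|u(t_*+\tau)\|_{L^2(B(z,C_1\tau))}\ge c_0/2\qquad(\tau\ge1). \tag{6.3}$$
Put $\delta=c_0^2/32$, and choose an integer $N$ with $C_SN^{-1/q'}\le c_0/4$.

**Step 2: time scales.** Assume $K(E-\delta)<\infty$. Let $\eta>0$ be small, depending on $E_0$ and $K(E-\delta)$. Since $2\alpha/q>1$, (4.1) allows us to choose $1=\tau_0<\tau_1<\dots<\tau_N=L$ with the following property. Every $f$ with $\|f\|_2=1$, supported in a ball of radius $C_1\tau_n$, satisfies
$$\|e^{-itH}f\|_{(L^\alpha\cap L^\infty)([\tau_{n+1}-\tau_n,\infty);L^m)}\le\eta. \tag{6.4}$$
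Let $T=T(E_0,\epsilon,L)$ be given by Lemma 6.2.

**Step 3: finding a dispersed wave inside $u$.** Let $\mathcal E(u)\le E$. By (6.2) we may assume that there is a first time $t_1\ge0$ with $\|u(t_1)\|_m\ge\epsilon$, and then $\|u\|_{S([0,t_1])}\le1$.

Take the subinterval of $[t_1,t_1+T]$ given by Lemma 6.2, and extend it to the left until $\|u\|_m=\epsilon$. This produces $t_*$ such that
$$[t_*,t_*+L]\subset[t_1,t_1+T],\qquad\|u(t_*)\|_m=\epsilon,\qquad\|u\|_m\le\epsilon\ \text{ on }[t_*,t_*+L].$$
By (6.2) and the pigeonhole principle, $\|F(u)\|_{L^{q'}L^{m'}}\le N^{-1/q'}$ on one of the intervals $[s,s']=[t_*+\tau_n,t_*+\tau_{n+1}]$. Thus
$$\|u(s')-e^{-i(s'-s)H}u(s)\|_2\le c_0/4 .$$
Let $f$ be the restriction of $u(s)$ to $B(z,C_1\tau_n)$, normalized in $L^2$. Put
$$h=e^{-i(s'-s)H}f,\qquad\beta=\langle u(s'),h\rangle,\qquad\zeta=(H+1)^{-1}h .$$
By (6.3), $c_0/4\le|\beta|\le\sqrt{E_0}$. Also $\|\zeta\|_*\le1$. The resolvent $(H+1)^{-1}$ commutes with the flow, and it is a contraction on $L^m$ because $V\ge0$. So (6.4) gives
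$$\|\zeta\|_m\le\eta,\qquad\|e^{-itH}\zeta\|_{S([0,\infty))}\le\eta .$$

**Step 4: removing it.** Let $v$ solve (1.1) with $v(s')=u(s')-\beta\zeta$. Then
$$\|v(s')\|_*^2=\|u(s')\|_*^2-2|\beta|^2+|\beta|^2\|\zeta\|_*^2\le\|u(s')\|_*^2-c_0^2/16 .$$
Hence $\mathcal E(v)\le E-c_0^2/16+C_{E_0}\eta\le E-\delta$ for small $\eta$.

Apply Lemma 4.1 with $A=H$ and $\mathcal R=\beta e^{-i(t-s')H}\zeta$. For small $\eta$ it gives $\|u\|_{S([s',\infty))}\le K(E-\delta)+1$. Since $s'-t_1\le T$,
$$\|u\|_{S([0,\infty))}\le2+C_{E_0}T^{1/\alpha}+K(E-\delta).$$
This bound does not depend on $u$. ∎

### 6.4. Convergence in $H^1$

Split $[0,\infty)$ into boundedly many intervals with small $S$ norm, and use (4.2) and (4.3). This has two consequences.

1. $F(u)\in L^{q'}L^{m'}$. Hence $e^{itH}u(t)$ converges to some $u_+$ strongly in $L^2$, and therefore weakly in $H^1$.
2. Any two solutions with $\mathcal E\le E$ satisfy $\|u(0)-v(0)\|_2\le C_E\|u(t)-v(t)\|_2$ for all $t\ge0$.

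Let $v_n$ be the solution with $v_n(n)=e^{-inH}u_+$. By (4.1) and density, $\|e^{-inH}u_+\|_m\to0$, so $\mathcal E(v_n)\to\|u_+\|_*^2$. By the two facts above, $v_n(0)\to u(0)$ in $L^2$, and hence weakly in $H^1$. Lower semicontinuity gives $\mathcal E(u)\le\|u_+\|_*^2$. Therefore
$$\|e^{itH}u(t)\|_*^2=\|u(t)\|_*^2\le\mathcal E(u)\le\|u_+\|_*^2 .$$
Together with weak convergence, this gives $e^{itH}u(t)\to u_+$ in $H^1$. Since $e^{-itH}$ preserves $\|\cdot\|_*$, Theorem A follows. ∎
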